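\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Local oscillation under a Ricci lower bound]{Local oscillation theory of plurisubharmonic functions under a Ricci lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u\le 0$ be plurisubharmonic on a geodesic ball of a K\"ahler manifold with Ricci curvature bounded below. We prove that if $\{u<-1\}$ has relative volume $\varepsilon$, then $\{u<-t\}$ has relative volume at most $(\varepsilon|\log\varepsilon|^{C})^t$ in the half ball, for all $t\ge1$. The power of $\varepsilon$ is optimal and $C$ depends only on the dimension. The ball may be arbitrarily collapsed and need not be pseudoconvex or polarized. We deduce local John--Nirenberg and Remez inequalities and a two-sided estimate for weighted Bergman kernels. We also show that the Demailly--Koll\'ar semicontinuity theorem holds along collapsing Gromov--Hausdorff sequences, and that limits of holomorphic functions have the strong unique continuation property.
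\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a K\"ahler manifold of complex dimension $n$. We write $B_r=B(p,r)$ for geodesic balls and $|E|$ for the volume of $E$. The \emph{upper oscillation} of a plurisubharmonic (psh) function $u$ on a ball $B$ is
$$
UO_B(u):={\sup}_B\,u-\frac1{|B|}\int_B u .
$$
In $\mathbb C^n$, Brudnyi \cite{Bru} proved that psh functions are locally of bounded mean oscillation. Chen and Wang \cite{CW} bounded the upper oscillation, also on polydiscs of finite type, and used the resulting John--Nirenberg inequality to estimate weighted Bergman kernels. These results belong with the theorems of Skoda \cite{Sko}, Zeriahi \cite{Zer} and Demailly--Koll\'ar \cite{DK}. All of them say that the sublevel sets of a psh function shrink exponentially, in a uniform way.

The argument of \cite{CW} has two ingredients: Harnack's inequality, and the convexity of $\sup_{B_r}u$ in $\log r$. On a manifold the first needs only a lower bound for the Ricci curvature. The second is the three circle theorem, which by Liu \cite{Liu} is tied to the holomorphic sectional curvature. It is natural to ask how much of the theory survives under a Ricci lower bound alone. For non-collapsed manifolds there is a rich local function theory; see \cite{DS,LSz} and the recent preprint \cite{NC}. Uniform Skoda estimates are also known for globally defined potentials in holomorphic families \cite{DGG,YLi}. On a collapsed ball, however, there are no holomorphic charts of definite size, and there may be no strictly psh function at all.

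Our starting point is the following observation:

\smallskip
\emph{Convexity in the radius can be replaced by convexity in the level, and the latter involves only the Ricci curvature.}
\smallskip

In Theorems \ref{th:1} and \ref{th:2} we assume that
\begin{equation}\label{eq:ric}
B_{2R}\ \text{has compact closure, and}\ \ \Ric\ge -R^{-2}\omega\ \ \text{on } B_{2R}.
\end{equation}
The letters $C,c$ denote positive constants depending only on $n$.

\begin{theorem}\label{th:1}
Let $u\le0$ be psh on $B_{2R}$ and let $0<\varepsilon\le 1/10$. If $|\{u<-1\}|\le\varepsilon\,|B_{2R}|$, then
$$
|\{u<-t\}\cap B_R|\le\left(\varepsilon\,|\log\varepsilon|^{C}\right)^{t}|B_R|\qquad\text{for all } t\ge1 .
$$
\end{theorem}

\textbf{Remark}: (i) The power of $\varepsilon$ is optimal; see Section 2. We do not know whether the logarithm is needed.

(ii) The inequality has the shape of Borell's lemma for convex functions \cite{Bor} and of the geometric lemma of Nazarov--Sodin--Volberg \cite{NSV}. For $n\ge2$ it fails for subharmonic functions, as the Newtonian kernel shows.

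\medskip

Already one fixed value of $\varepsilon$ gives a local oscillation theory.

\begin{theorem}\label{th:2}
Let $u$ be psh, nonconstant and bounded above on $B_{2R}$, and put $N:=\sup_{B_{2R}}u-\sup_{B_R}u$.
\begin{enumerate}
\item (John--Nirenberg inequality) We have
$$
\frac1{|B_R|}\int_{B_R}\exp\Big(\frac cN\big({\sup}_{B_{2R}}u-u\big)\Big)\le C.
$$
\item (Remez inequality) For every $E\subset B_R$ of positive volume,
$$
{\sup}_{B_{2R}}u\le{\sup}_E\,u+CN\log\frac{2|B_R|}{|E|}.
$$
\item For $x\in B_{R/2}$ and $r\le R/2$ we have $UO_{B(x,r)}(u)\le CN(\log (R/r))^{1-c}$.
\item For $0<\alpha\le c/N$, the Bergman kernel of $B_R$ for the measure $e^{-\alpha u}\,d\mathrm{vol}$ satisfies
$$
C^{-1}\le K_{\alpha u,B_R}(p)\cdot|B_R|\cdot e^{-\alpha\sup_{B_R}u}\le C.
$$
\end{enumerate}
\end{theorem}

Take $u=\log|f|$ and let $E$ be a small ball in (2). This shows that the vanishing order of a holomorphic function at any point of $B_R$ is at most $C\log(\sup_{B_{2R}}|f|/\sup_{B_R}|f|)$. Note that (3) is weaker than its Euclidean counterpart: we do not claim a bound independent of $r$.

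The optimal exponent in Theorem \ref{th:1} matters when one passes to limits. Let $(M_i,\omega_i,p_i)$ be complete K\"ahler manifolds of dimension $n$ with $\Ric\ge-\omega_i$, and let $\nu_i$ be the volume measure divided by $|B(p_i,1)|$. A subsequence converges in the pointed measured Gromov--Hausdorff sense to a space $(X,p,\nu)$, possibly of smaller dimension \cite{CC97}. We realize this convergence inside one proper metric space $Y$. For functions $u_i\le0$ on $B(p_i,2)$ and $u:B(p,2)\to[-\infty,0]$, we say that $u_i\to u$ \emph{in measure} if $(\mathrm{id},u_i)_*\nu_i\to(\mathrm{id},u)_*\nu$ weakly on $Y\times[-\infty,0]$.

\begin{theorem}\label{th:3}
Let $u_i\le 0$ be psh on $B(p_i,2)$, and suppose that $u_i\to u$ in measure.
\begin{enumerate}
\item Either $u=-\infty$ a.e. on $B(p,1)$, or $e^{-\alpha u}\in L^1(B(p,1),\nu)$ for some $\alpha>0$.
\item If $e^{-\alpha u}\in L^1(B(p,2),\nu)$, then for every $0<\alpha'<\alpha$,
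$$
\int_{B(p_i,1)}e^{-\alpha' u_i}\,d\nu_i\longrightarrow\int_{B(p,1)}e^{-\alpha' u}\,d\nu .
$$
\item Let $f$ be a locally uniform limit of uniformly bounded holomorphic functions on $B(p_i,2)$. If $f$ vanishes to infinite order at a point of $B(p,1)$, then $f\equiv0$ on $B(p,1)$.
\end{enumerate}
\end{theorem}

\textbf{Remark}: For a fixed manifold, (2) is contained in the main theorem of \cite{DK}; see \cite{GZ} for an effective version. Statement (3) contrasts with the real theory: Deng and Zhao \cite{DZ} found harmonic functions on $RCD(K,N)$ spaces that vanish to infinite order at a point.

\medskip

Our convexity statement, Proposition \ref{pr:convex}, is a local version of the positivity theorems of Schumacher \cite{Sch} and P\u aun \cite{Pau} for families of twisted K\"ahler--Einstein metrics. The weights $(u+t)_+$ come from the work of Berndtsson \cite{Bern15} and Berndtsson--Lempert \cite{BL}. The main work is to make these ideas function on a ball whose boundary has no convexity, without losing the exponent.

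\section{A model case}

This section is motivation only. Let $D\subset\mathbb C^n$ be bounded and pseudoconvex, let $u\le0$ be psh, and let $K_t$ be the Bergman kernel of $D$ with weight $e^{-A(u+t)_+}$. By Berndtsson's theorem \cite{Bern06}, $\log K_t(z)$ is convex in $t$. Hence
\begin{equation}\label{eq:model}
K_t/K_0\ge (K_1/K_0)^t,\qquad t\ge1 .
\end{equation}
Here $K_0$ is the unweighted kernel, while $1/K_1\le\int_De^{-A(u+1)_+}$, which tends to $|\{u\le-1\}|$ as $A\to\infty$. So the smallness of one sublevel set is passed on to all deeper levels.

For example, let $D$ be the unit disc and $u=\log|z|^2/|\log\varepsilon|$. Then $\{u<-t\}$ has relative area exactly $\varepsilon^t$, which shows that the exponent in Theorem \ref{th:1} is optimal.

On a geodesic ball H\"ormander's estimate is not available, and neither is \eqref{eq:model}. We shall replace $\log(K_t/K_0)$ by the solution $\Phi_t$ of an equation of the form
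$$
(\lambda\omega+dd^c\Phi_t)^n\approx e^{\Phi_t-A(u+t)_+}(\lambda\omega)^n ,
$$
modified so that $\Phi_t$ is almost zero near the boundary. With $\lambda$ fixed, this works only for a bounded range of $t$. We therefore double $t$ repeatedly and increase $\lambda$ at each step. A step costs only $O(\log\lambda)$, and these costs are summable relative to $t$.

\section{Proof of Theorem \ref{th:1}}

\subsection{Setting}
Until \S\ref{ss:end} we assume that $n\ge2$, that $B_{100}$ has compact closure and nonempty boundary, and that $\Ric\ge-\omega$ on $B_{100}$. Fix a smoothly bounded domain $\Omega$ with $\overline{B_8}\subset\Omega\subset\subset B_9$, and put $m(E)=|E|/|\Omega|$. Unless we say otherwise, functions are smooth on $\overline\Omega$.

Let $dd^c=i\partial\bar\partial$. For $\theta=\lambda\omega$ with $\lambda>0$ we write $\theta_\Phi=\theta+dd^c\Phi$ and $\Delta_\theta=\tr_\theta dd^c$. Since $\log x\le x-1$,
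\begin{equation}\label{eq:amgm}
\log(\theta_\Phi^n/\theta^n)\le\Delta_\theta\Phi\qquad\text{if }\theta_\Phi>0 .
\end{equation}
Besides Bishop--Gromov comparison, we use three known facts.

\medskip
\textbf{Fact 1} (\cite{SC,LS}): For Lipschitz $g$ with compact support in $B_9$,
$$\|g\|_{L^{2n/(n-1)}(m)}\le C\|\nabla g\|_{L^2(m)}.$$

\textbf{Fact 2} (\cite[Theorem 6.33]{CC96} and a covering): For $1\le r<r'\le8$ there is $f\in C_0^\infty(B_{r'})$ with $0\le f\le1$, $f=1$ on $B_r$ and $|\Delta_\omega f|\le C(r'-r)^{-2}$.

\medskip
\textbf{Fact 3} (\cite[Theorem 1.1]{GL}): Let $F(x,y)$ be smooth on $\overline\Omega\times\mathbb R$ with $F_y>0$, and let $b$ be a constant with $F(\cdot,b)\le0$. Then the problem
$$
\theta_\Phi^n=e^{F(x,\Phi)}\theta^n,\qquad \theta_\Phi>0,\qquad\Phi|_{\partial\Omega}=b
$$
has a solution $\Phi\in C^\infty(\overline\Omega)$.

\medskip
No pseudoconvexity is needed in Fact 3, because $b$ is a subsolution. By the maximum principle the solution is unique and $\Phi\ge b$. By the implicit function theorem it depends smoothly on parameters in $F$.

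We also need a form of Yau's uniform estimate. Its proof is in the Appendix.

\begin{lemma}\label{le:yau}
Suppose that $\theta_h\ge\theta/2$, $\theta_\Phi\ge0$, and $h\le\Phi$ on $\partial\Omega$. If $\theta_\Phi^n\le\theta_h^n+A\mathbf 1_E\,\theta^n$ on $\{h>\Phi\}$, where $A\ge 0$, then
$$h-\Phi\le C\lambda A\,m(E)^{1/2n}.$$
\end{lemma}

Finally, let $\varrho$ be the distance to $\partial\Omega$. Suppose that functions $\Phi_k$ vanish on $\partial\Omega$, and that on a fixed collar $\{\varrho\le\varrho_0\}$ they are subharmonic with $0\le\Phi_k\le O(1/k)$. Comparison with a harmonic function on the collar gives $d\Phi_k=e_k\,d\varrho$ on $\partial\Omega$, with $e_k=O(1/k)$. On the complex tangent space of $\partial\Omega$ we then have $dd^c\Phi_k=e_k\,dd^c\varrho$. Thus
\begin{equation}\label{eq:bdry}
|\nabla\Phi_k|=O(1/k)\quad\text{and}\quad dd^c\Phi_k|_{T^{\mathbb C}\partial\Omega}=O(1/k)\qquad\text{on }\partial\Omega .
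\end{equation}
Constants in $O(\cdot)$ may depend on all the data except $k$ and the parameter $t$ below. They disappear when we let $k\to\infty$.

\subsection{Convexity in the level}

\begin{proposition}\label{pr:convex}
Let $\theta=\lambda\omega$ with $\lambda\ge2$, and let $0<\kappa\le1$, $0<s<T$, $\delta>0$. Let $f\in C_0^\infty(\Omega)$ and $U$ satisfy
$$
0\le f\le1,\quad\Delta_\theta f\le\kappa/4,\qquad U\le0,\quad dd^cU\ge-\theta/2,\quad U\le-T\ \text{on }\{f<1\}.
$$
Then there are functions $\Phi_s,\Phi_T$ such that for $t\in\{s,T\}$ we have $\theta_{\Phi_t}>0$ and
\begin{gather}
0\le\Phi_t\le tf+\delta,\label{eq:c1}\\
0\le\log(\theta_{\Phi_t}^n/\theta^n)-\Phi_t+(U+t)_+\le\kappa t+\delta,\label{eq:c2}
\end{gather}
and moreover
\begin{equation}\label{eq:c3}
\Phi_T\ge (T/s)\,\Phi_s-\delta .
\end{equation}
\end{proposition}

\begin{proof}
Choose a smooth convex function $\sigma$ on $\mathbb R$ with $\sigma=0$ on $(-\infty,0]$, $0\le\sigma'\le1$ and $x_+-\delta\le\sigma(x)\le x_+$. Choose a smooth concave nondecreasing function $\gamma\le1$ with $\gamma(x)=x$ for $x\le1/2$. For large $k$ and $t>0$ put
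$$
\beta(t,y)=y+\kappa t\,\gamma\Big(\frac{ky}{\kappa t}\Big).
$$
This function is concave in $(t,y)$ and $\beta_y\ge1$. For $y\ge0$ we have $y\le\beta\le y+\kappa t$ and $0\le\beta_t\le1$. By Fact 3 there is a solution $\Phi=\Phi_t\ge0$ of
\begin{equation}\label{eq:ma}
\log(\theta_\Phi^n/\theta^n)=F:=\beta(t,\Phi)-\sigma(U+t),\qquad\Phi|_{\partial\Omega}=0 .
\end{equation}
It satisfies \eqref{eq:c2}. From now on $0<t\le T$.

\smallskip
\emph{Step 1: upper bound.} We claim that
\begin{equation}\label{eq:upper}
\Phi\le tf+\frac{\kappa t}{4k}.
\end{equation}
Otherwise $\Phi-tf$ has an interior maximum larger than $\kappa t/4k$. Since $\sigma(U+t)\le tf$, at that point
$$
F>\kappa t/4\ge t\Delta_\theta f\ge\Delta_\theta\Phi,
$$
contradicting \eqref{eq:amgm}. This proves \eqref{eq:upper}, and hence \eqref{eq:c1} for large $k$.

Fix a collar $\mathcal C=\{\varrho\le\varrho_0\}$ on which $\varrho$ is smooth and $f=0$. By \eqref{eq:upper}, on $\mathcal C$ we have $F=(1+k)\Phi\in[0,T]$. So $\Phi$ is subharmonic there and \eqref{eq:bdry} applies.

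\smallskip
\emph{Step 2: the velocity at the boundary.} Let dots denote $t$-derivatives, and let $L=\tr_{\theta_\Phi}dd^c$. Differentiating \eqref{eq:ma} gives
$$
L\dot\Phi=\beta_y\dot\Phi+\beta_t-\sigma'(U+t).
$$
Hence $|\dot\Phi|\le1$ on $\Omega$, and $L\dot\Phi=(1+k)\dot\Phi$ on $\mathcal C$. We use a barrier of the type introduced by Guan \cite{Guan}:
$$
w=\Phi+q(\varrho)+c_0\varrho^2,\qquad q(\varrho)=\frac{\tau^2}{A}\big(1-e^{-A\varrho/\tau}\big),\qquad\tau=\sqrt{2nA/k}.
$$
The constants $c_0$ (small) and $A$ (large) are independent of $k$ and $t$. Since $0\le q'\le\tau$ and $L\Phi=n-\tr_{\theta_\Phi}\theta$, for small $c_0$ and large $k$ we have on $\mathcal C$
$$
Lw\le n-\tr_{\theta_\Phi}\big(\theta/2+|q''|\,i\partial\varrho\wedge\bar\partial\varrho\big).
$$
Where $\varrho\le\tau/A$ we have $|q''|\ge A/e$. As $\theta_\Phi^n\le e^T\theta^n$, the arithmetic--geometric mean inequality gives $Lw\le0$ there, once $A$ is large. Where $\varrho\ge\tau/A$ we have $w\ge n/k$, so $Lw\le n\le kw$. Thus $Lw\le(1+k)w$ on $\mathcal C$, and the maximum principle yields $|\dot\Phi|\le w/(c_0\varrho_0^2)$. Together with \eqref{eq:bdry}, this gives $|\nabla\dot\Phi|^2=O(1/k)$ on $\partial\Omega$.

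On $\partial\Omega$ the form $\partial\dot\Phi$ is a multiple of $\partial\varrho$, and $\theta_\Phi^n=\theta^n$. Using \eqref{eq:bdry} again, we get
\begin{equation}\label{eq:vel}
|\partial\dot\Phi|^2_{\theta_\Phi}=\frac{n\,i\partial\dot\Phi\wedge\bar\partial\dot\Phi\wedge\theta_\Phi^{n-1}}{\theta_\Phi^n}=O(1/k)\qquad\text{on }\partial\Omega .
\end{equation}

\smallskip
\emph{Step 3: the geodesic curvature.} Fix $t$ and put $G=\ddot\Phi-|\partial\dot\Phi|^2_{\theta_\Phi}$. We show that $G(x)\ge0$ if $x$ is an interior minimum point of $G$.

Replace $t$ by $t+z_0+\bar z_0$, with $z_0\in\mathbb C$ near $0$. In coordinates $z$ centered at $x$, let $P(z_0,z)$ be the sum of $\Phi$ and a local potential of $\theta$. On $\{z_0=0\}$ we have
$$
G=P_{0\bar0}-P^{i\bar j}P_{0\bar j}P_{i\bar0},
$$
where $i,j$ run from $1$ to $n$. Substitute $z+z_0\xi(z)$ for $z$, with $\xi$ holomorphic. This leaves the formula for $G$ unchanged, and it replaces $P_0$ by $P_0+\xi^lP_l$ on $\{z_0=0\}$. So we can choose an affine $\xi$ such that, in the new coordinates, $P_{0\bar j}=P_{0i\bar j}=0$ at $x$. Then $P_{0\bar0}\ge G$ with equality at $x$, so $P_{0\bar0}(0,\cdot)$ has a local minimum at $x$. At this point, therefore,
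$$
0\le P^{i\bar j}P_{0\bar0i\bar j}=(\log\det P_{i\bar j})_{0\bar0}=(dd^cF-\Ric)(Z,\bar Z).
$$
Here $Z=\partial/\partial z_0$ in the new coordinates, and $dd^c$ acts on all $n+1$ variables. The Jacobian of the substitution contributes only a pluriharmonic term.

By concavity of $\beta$ and convexity of $\sigma$,
$$
dd^cF\le\beta_y\,dd^c\Phi-\sigma'\,dd^cU\le\beta_y\,dd^c\Phi+\theta/2 .
$$
Also $-\Ric\le\theta/2$, and $dd^c\Phi(Z,\bar Z)=G(x)-\theta(Z,\bar Z)$. Hence
$$
0\le\beta_yG(x)+(1-\beta_y)\,\theta(Z,\bar Z)\le\beta_yG(x),
$$
as claimed.

Since $\ddot\Phi=0$ on $\partial\Omega$, it now follows from \eqref{eq:vel} that $\ddot\Phi\ge G\ge-O(1/k)$ on $\Omega$, uniformly for $0<t\le T$. By \eqref{eq:upper}, $\Phi_t\to0$ as $t\to0$. Therefore $\Phi_T\ge(T/s)\Phi_s-O(1/k)$, which gives \eqref{eq:c3} for large $k$.
\end{proof}

\subsection{Cut-off functions}
To apply Proposition \ref{pr:convex} to a given psh function, we must push it down near the boundary without losing much positivity. We first construct cut-off functions that are correct outside a set of small volume, using Berman's approximation of envelopes \cite{Berm}.

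\begin{lemma}\label{le:crude}
Let $0\le f\in C_0^\infty(\Omega)$ with $\Delta_\omega f\le a$, where $a>0$. For every $\delta>0$ there is $\psi\le f$ with $\omega_\psi>0$ and $m(\{\psi<f-\delta\})\le a$.
\end{lemma}

\begin{proof}
Solve $\omega_{\psi_k}^n=e^{k(\psi_k-f)}\omega^n$ with zero boundary values. By \eqref{eq:amgm} and the maximum principle, $0\le\psi_k\le f+a/k$. Near $\partial\Omega$ the function $\psi_k$ is subharmonic, so \eqref{eq:bdry} and Stokes' theorem give $\int_\Omega\omega_{\psi_k}^n=\int_\Omega\omega^n+O(1/k)$. With $E=\{\psi_k<f-\delta/2\}$ we obtain
$$
1-O(1/k)\le e^a(1-m(E))+e^{-k\delta/2}.
$$
Since $1-e^{-a}<a$, we may take $\psi=\psi_k-a/k$ with $k$ large.
\end{proof}

Convexity now removes the exceptional set.

\begin{proposition}\label{pr:cut}
Let $1\le r<r'\le8$ with $r'-r\le1$, and let $0<\eta\le1/2$. There is a function $\chi\le0$ with
$$
\chi\ge-\eta\ \text{ on }\overline{B_r},\qquad\chi\le-1\ \text{ on }\overline\Omega\setminus B_{r'},\qquad dd^c\chi\ge-\big(\eta(r'-r)\big)^{-C}\omega .
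$$
\end{proposition}

\begin{proof}
By Fact 2 there are $f_1,f_2,f_3\in C_0^\infty(B_{r'})$ with values in $[0,1]$ such that $f_1=1$ on $B_r$, $f_{i+1}=1$ on $\operatorname{supp}f_i$, and $|\Delta_\omega f_i|\le H:=C(r'-r)^{-2}$. We may assume $H\ge1$. Put $\lambda=8H/\eta$ and $\theta=\lambda\omega$. Let $T\in(0,1)$, to be fixed below.

Take $s\in(0,T)$ so small that $h:=s(f_1-4\eta)$ satisfies $\theta_h\ge\theta/2$ and
$$
\log(\theta_h^n/\theta^n)=s\Delta_\theta f_1+O(s^2)\ge-\eta s .
$$
The size of $s$ depends on the manifold, but it will not enter the result. Lemma \ref{le:crude} gives $\psi\le Tf_2$ with $\omega_\psi>0$ such that $E=\{\psi<Tf_2-\eta s\}$ has $m(E)\le TH$. Apply Proposition \ref{pr:convex} with
$$
U=\psi-T,\qquad f=f_3,\qquad\kappa=\eta,\qquad\delta=\eta s .
$$
On $\{h>\Phi_s\}$ we have $f_1>0$, hence $f_2=1$, and \eqref{eq:c2} gives
$$
\log(\theta_{\Phi_s}^n/\theta^n)\le s-2\eta s-(U+s)_+ .
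$$
The right side is at most $s$. Outside $E$ it is at most $-\eta s$, since there $U\ge-\eta s$. So $\theta_{\Phi_s}^n\le\theta_h^n+3s\mathbf 1_E\theta^n$ on $\{h>\Phi_s\}$, and Lemma \ref{le:yau} yields
$$
h-\Phi_s\le C\lambda s\,(TH)^{1/2n}.
$$
Fix $T=H^{-1}(\eta/C\lambda)^{2n}$, so that the right side equals $\eta s$. Then $\Phi_s\ge(1-5\eta)s$ on $B_r$, and \eqref{eq:c3} gives $\Phi_T\ge(1-6\eta)T$ there.

Put $\chi=\Phi_T/T-1-\eta$. By \eqref{eq:c1}, $\chi\le0$ everywhere and $\chi\le-1$ outside $B_{r'}$. Moreover $\chi\ge-7\eta$ on $B_r$ and $dd^c\chi\ge-(\lambda/T)\omega$. It remains to replace $\eta$ by $\eta/7$.
\end{proof}

\subsection{From one level to all levels}
Volume is not convenient for the iteration, and we measure sets in a different way.

\begin{definition}
A set $E\subset\Omega$ is \emph{$a$-small} if there is a function $\varphi$ with $-1\le\varphi\le0$ and $\omega_\varphi\ge0$ on $\overline\Omega$, such that $\omega_\varphi^n\ge e^a\omega^n$ on $E$.
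\end{definition}

The next lemma is the Chern--Levine--Nirenberg inequality; see the Appendix.

\begin{lemma}\label{le:cln}
If $E\subset B_7$ is measurable and $a$-small, then $m(E)\le Ce^{-a}$.
\end{lemma}

In the next two statements $u$ is smooth, $u\le0$, and $dd^cu\ge-\Lambda\omega$ with $\Lambda\ge1$.

\begin{lemma}\label{le:step}
Let $1\le r<r'\le7$ with $r'-r\le1$. Let $a,t\ge1$, $0<\tau\le1$ and $1<q\le2$. If $\{u<-t\}\cap B_{r'}$ is $a$-small, then $\{u<-q(t+\tau)\}\cap B_r$ is $(qa-C\log Q)$-small, where
$$
Q=\frac{2\Lambda at}{\tau(r'-r)} .
$$
\end{lemma}

\begin{proof}
Let $\varphi$ be the function given by the hypothesis. Put
$$
A=a/\tau,\qquad s=A(t+\tau),\qquad T=qs,
$$
so that $2a\le s<T\le2Q$. Proposition \ref{pr:cut} with $\eta=1/T$ gives, after multiplication by $T$, a function $\chi\le0$ with $\chi\ge-1$ on $B_r$, $\chi\le-T$ outside $B_{r'}$, and $dd^c\chi\ge-Q^C\omega$. Put $U=Au+\chi$, and let $f$ be given by Fact 2 for the radii $7$ and $8$. We can choose $\lambda\le Q^C$ with $\lambda\ge T+2$ such that $\theta=\lambda\omega$ satisfies
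$$
dd^cU\ge-\theta/2,\qquad dd^c\chi\ge-\theta/2,\qquad\Delta_\theta f\le\frac1{4T}.
$$
Apply Proposition \ref{pr:convex} with $\kappa=1/T$ and $\delta=1$. We claim that
$$
\Phi_s\ge h:=a+\chi+\varphi-n\log\lambda-2 .
$$
Note that $\theta_h\ge\omega+\omega_\varphi$. Suppose that $h-\Phi_s$ has a positive maximum at $x$. Then $h(x)>0$, so $x\in B_{r'}$. At $x$ we have $\theta_h\le\theta_{\Phi_s}$, and \eqref{eq:c2} gives
$$
\log(\theta_h^n/\omega^n)\le n\log\lambda+\Phi_s-(U+s)_++2<a+\chi-(U+s)_+ .
$$
If $u(x)<-t$, the left side is at least $a$ and the right side is at most $a$. If $u(x)\ge-t$, then $U+s\ge\chi+a$; so the right side is at most $0$, while the left side is at least $0$. Both cases are impossible, and the claim follows.

Thus $\Phi_s\ge a-n\log\lambda-4$ on $B_r$. By \eqref{eq:c3},
$$
\Phi_T\ge qa-2n\log\lambda-9\qquad\text{on }B_r .
$$
By \eqref{eq:c1}, the function $\varphi'=\Phi_T/\lambda-1$ takes values in $[-1,0]$. On $\{u<-q(t+\tau)\}$ we have $U+T<0$, so \eqref{eq:c2} gives $\omega_{\varphi'}^n\ge e^{\Phi_T}\omega^n$ there.
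\end{proof}

\begin{proposition}\label{pr:iter}
Let $1\le r\le6$ and $a\ge2$. If $\{u<-1\}\cap B_{r+1}$ is $a$-small, then
$$
m(\{u<-t\}\cap B_r)\le\exp\big(-t\,(a-C\log(a\Lambda))\big),\qquad t\ge1 .
$$
\end{proposition}

\begin{proof}
Put $\ell=\log(a\Lambda)$, $\tau=1/a$ and $r_j=r+2^{-j}$. Define
$$
t_0=1,\quad t_{j+1}=2(t_j+\tau),\qquad a_0=a,\quad a_{j+1}=2a_j-C_1(j+1)\ell,
$$
where $C_1=C_1(n)$ is large. Then
$$
t_j+2\tau=2^j(1+2\tau),\qquad 2^j(a-2C_1\ell)\le a_j\le2^ja .
$$
We may assume that $a\ge3C_1\ell+2$, since otherwise there is nothing to prove. In particular $a_j\ge1$. For the data $a_j,t_j,\tau,r_{j+1},r_j$, the quantity $Q$ in Lemma \ref{le:step} satisfies $\log Q\le C(j+1)\ell$, with $C$ independent of $C_1$. Induction with $q=2$ therefore shows that $\{u<-t_j\}\cap B_{r_j}$ is $a_j$-small.

Given $t\ge1$, choose $j$ with $t_j\le t<t_{j+1}$, and put $q=\max\{1,t/(t_j+\tau)\}$. If $q>1$, apply Lemma \ref{le:step} once more. In either case $\{u<-t\}\cap B_r$ is $a'$-small, with
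$$
a'=qa_j-C_1(j+1)\ell\ge q2^j(a-3C_1\ell)\ge\frac{t\,(a-3C_1\ell)}{1+2/a}\ge t\,(a-3C_1\ell-2).
$$
Lemma \ref{le:cln} completes the proof.
\end{proof}

\subsection{Sets of small volume}
We now prove an almost exact converse to Lemma \ref{le:cln}. It plays the role of Ko\l odziej's estimate \cite{Kol}. We first get a converse with a poor exponent, and then improve it by applying Proposition \ref{pr:iter} to the solution of a Monge--Amp\`ere equation.

\begin{proposition}\label{pr:base}
Let $E$ be compact with $m(E)\le e^{-\mu}$, where $\mu$ is larger than a constant depending on $n$.
\begin{enumerate}
\item If $E\subset\overline{B_7}$, then $E$ is $\frac{\mu}{5n}$-small.
\item If $E\subset B_6$, then $E$ is $(\mu-C\log\mu)$-small.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{pr:cut} there are $\chi\le0$ and $\lambda$, with $2\mu\le\lambda\le\mu^C$, such that for $\theta=\lambda\omega$
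$$
\chi\ge-\frac1\mu\ \text{ on }\overline{B_7},\qquad\chi\le-2\mu\ \text{ on }\partial\Omega,\qquad dd^c\chi\ge-\frac{\theta}{2n\mu}.
$$
Then $h=\chi-1/\mu$ satisfies $\theta_h\ge\theta/2$ and $\theta_h^n\ge e^{-1/\mu}\theta^n\ge e^h\theta^n$.

Given $0\le b\le\mu$, choose $g$ with $0\le g\le e^b$, $g=e^b$ on $E$, and $m(\operatorname{supp}g)\le2e^{-\mu}$. By Fact 3 we can solve
\begin{equation}\label{eq:psi}
\theta_\Psi^n=(1+g)e^\Psi\theta^n,\qquad\Psi|_{\partial\Omega}=-2\mu .
\end{equation}
The maximum principle gives $-2\mu\le\Psi\le0$. The function $\varphi=\Psi/\lambda$ shows that
\begin{equation}\label{eq:good}
E\cap\{\Psi\ge-2\}\ \text{ is $(b-2)$-small}.
\end{equation}

(1) Take $b=\mu/4n$. On $\{h>\Psi\}$ we have $\theta_\Psi^n\le\theta_h^n+g\,\theta^n$. Lemma \ref{le:yau} gives $h-\Psi\le C\lambda e^{-\mu/4n}\le1$. So $\Psi\ge-2$ on $\overline{B_7}$, and (1) follows from \eqref{eq:good}.

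(2) Take $b=\mu-A\log\mu$, with $A=A(n)$ to be chosen. Let $\Psi_0$ solve \eqref{eq:psi} with $g=0$. The maximum principle gives $h\le\Psi_0$ and $\Psi\le\Psi_0$. As $\Psi-\Psi_0\le0$ vanishes on $\partial\Omega$, Stokes' theorem shows that
$$
\int_\Omega(\theta_\Psi^n-\theta_{\Psi_0}^n)=\int_{\partial\Omega}d^c(\Psi-\Psi_0)\wedge\sum_j\theta_\Psi^j\wedge\theta_{\Psi_0}^{n-1-j}\ge0 .
$$
Hence
$$
\int_\Omega(e^{\Psi_0}-e^\Psi)\,dm\le\int_\Omega g\,e^\Psi dm\le2\mu^{-A}.
$$
On $E_1=\overline{B_7}\cap\{\Psi\le-3/\mu\}$ the integrand on the left is at least $e^{-2/\mu}-e^{-3/\mu}\ge1/(2\mu)$. So $m(E_1)\le\mu^{2-A}$. By (1), $E_1$ is $a$-small with $a=(A-2)(\log\mu)/5n$.

Apply Proposition \ref{pr:iter} to $u=\mu\Psi/3$, with $\Lambda=\mu\lambda$ and $r=6$. Since $\lambda\le\mu^C$ with $C$ independent of $A$, we can fix $A$ so that $a-C\log(a\Lambda)\ge15n$ for all large $\mu$. Taking $t=\mu/3$, we get
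$$
m(\{\Psi<-1\}\cap B_6)\le e^{-5n\mu}.
$$
By (1) again, the compact set $E\cap\{\Psi\le-2\}$ is $\mu$-small. The average of the corresponding function and the one in \eqref{eq:good} shows that $E$ is $(b-2-n)$-small.
\end{proof}

\subsection{End of the proof}\label{ss:end}
Still in the setting above, let $u\le0$ be psh on $B_{100}$ with $m(\{u<-1\}\cap\Omega)\le e^{-\mu}$, where $\mu$ is large. We claim that
\begin{equation}\label{eq:special}
m(\{u<-t\}\cap B_4)\le(\mu^Ce^{-\mu})^t,\qquad t\ge1 .
\end{equation}
Fix $t$ and $0<\delta<1/2$. The function $\max\{u,-3t\}$ is bounded and psh. By \cite[Theorem 2]{BK} it is, near $\overline\Omega$, the decreasing limit of smooth functions $u_j$ with $dd^cu_j\ge-\omega$. By Dini's theorem, $v_j=(u_j-\delta)/(1+2\delta)$ is nonpositive on $\overline\Omega$ for large $j$.

The compact set $\{v_j\le-1\}\cap\overline{B_5}$ lies in $\{u<-1\}$, so it is $(\mu-C\log\mu)$-small by Proposition \ref{pr:base}. Proposition \ref{pr:iter} then gives \eqref{eq:special} for $v_j$. The sets $\{v_j<-t\}$ increase to $\{u<-t-(2t-1)\delta\}$. Letting $j\to\infty$ and then $\delta\to0$, we obtain \eqref{eq:special}.

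Now assume only \eqref{eq:ric}, and rescale so that $R=100$. For $x\in B_R$, the ball of radius $100$ about $(x,0)$ in $M\times\mathbb C$ satisfies our standing assumptions. We apply \eqref{eq:special} to the pull-back of $u$. The product ball of radius $9$ lies in $B(x,9)\times B(0,9)$, and the one of radius $4$ contains $B(x,1)\times B(0,1)$. By Bishop--Gromov comparison, $|B(x,1)|$, $|B_R|$ and $|B_{2R}|$ are comparable, and $B_R$ is covered by at most $C$ balls $B(x,1)$. Thus for small $\varepsilon$,
$$
|\{u<-t\}\cap B_R|\le C\big(C\varepsilon|\log\varepsilon|^C\big)^t|B_R| .
$$
Since $|\log\varepsilon|\ge2$ and $t\ge1$, the constants can be absorbed into the power of the logarithm. When $\varepsilon$ is bounded below, the theorem is trivial for large $C$. \qed

\section{Proof of Theorem \ref{th:2}}

By the maximum principle $N>0$. We normalize $u$ so that $\sup_{B_{2R}}u=0$ and $N=1$.

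(1) The function $-u\ge0$ is superharmonic and $\inf_{B_R}(-u)=1$. Moser's weak Harnack inequality holds uniformly under \eqref{eq:ric} (see \cite{SC}), and gives
$$
\int_{B_{3R/2}}(-u)^{c}\le C|B_R| .
$$
Fix $\varepsilon=\varepsilon(n)$ so that the quantity $\varepsilon|\log\varepsilon|^C$ in Theorem \ref{th:1} is at most $e^{-2}$. By Chebyshev's inequality there is $A=A(n)$ such that $\{u<-A\}$ has relative volume at most $\varepsilon$ in every ball $B(x,R/2)$ with $x\in B_R$. Apply Theorem \ref{th:1} to $u/A$ on these balls, and cover $B_R$ by at most $C$ balls $B(x,R/4)$. We get $|\{u<-At\}\cap B_R|\le Ce^{-2t}|B_R|$ for $t\ge1$, which implies (1).

(2) By (1), $|E|\,e^{-c\sup_Eu}\le C|B_R|$.

(3) Choose $k\ge1$ with $R/2<2^kr\le R$, and put $S_j=\sup_{B(x,2^{k-j}r)}u$ for $0\le j\le k$. We use (2) with $E=B(x,r)$, together with volume comparison. On $B_{2R}$ it gives $S_0-S_k\le Ck$. On $B(x,2^{k-j}r)$ it gives
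$$
S_j-S_k\le C_2(k-j)(S_j-S_{j+1}),\qquad 0\le j<k,
$$
with $C_2=C_2(n)\ge2$. Equivalently,
$$
S_{j+1}-S_k\le\Big(1-\frac1{C_2(k-j)}\Big)(S_j-S_k).
$$
Multiplying these inequalities for $j\le k-2$, we get $S_{k-1}-S_k\le Ck^{1-1/C_2}$. Finally, (1) on $B(x,2r)$ and Jensen's inequality give $UO_{B(x,r)}(u)\le C(S_{k-1}-S_k)$.

(4) Recall that $K_{\alpha u,B_R}(p)$ is the supremum of $|f(p)|^2/\int_{B_R}|f|^2e^{-\alpha u}$ over holomorphic $f\not\equiv0$. The lower bound follows from (1) by taking $f=1$. The upper bound follows from the mean value inequality $|f(p)|^2\le C|B_R|^{-1}\int_{B_R}|f|^2$ of Li--Schoen \cite{LS}. \qed

\section{Proof of Theorem \ref{th:3}}

By volume comparison, metric spheres of positive radius in $X$ are $\nu$-null. Hence, for $r=1,2$, the distribution of $u_i$ on $B(p_i,r)$ converges weakly on $[-\infty,0]$ to that of $u$ on $B(p,r)$.

(1) Suppose that $u>-\infty$ on a subset of $B(p,1)$ of positive measure. Then $\sup_{B(p_i,1)}u_i\ge-A$ for some $A>0$ and all large $i$. By Theorem \ref{th:2}(1), the integrals $\int_{B(p_i,1)}e^{-cu_i/A}d\nu_i$ are bounded for these $i$. The assertion follows from lower semicontinuity under weak convergence.

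(2) Fix $\alpha'<\alpha''<\alpha$, and put $A=\int_{B(p,2)}e^{-\alpha u}d\nu$. Choose $T$ so large that $\varepsilon:=2Ae^{-\alpha T}$ satisfies
$$
\varepsilon\le1/10,\qquad\varepsilon|\log\varepsilon|^C\le e^{-\alpha''T}.
$$
Since $\nu(\{u\le-T\})\le\varepsilon/2$, we have $\nu_i(\{u_i\le-T\})\le\varepsilon$ for large $i$. Theorem \ref{th:1}, applied to $u_i/T$, gives
$$
\nu_i(\{u_i<-s\}\cap B(p_i,1))\le e^{-\alpha''s}\qquad\text{for all }s\ge T .
$$
So for large $i$ the functions $e^{-\alpha'u_i}$ are uniformly integrable, and their integrals converge.

(3) We may assume that the holomorphic functions $f_i\to f$ satisfy $|f_i|\le1$. Then $\log|f_i|\to\log|f|$ in measure. Suppose that $f\not\equiv0$ on $B(p,1)$. As $f$ is continuous and $\nu$ has full support, (1) shows that $A:=\int_{B(p,1)}|f|^{-\alpha}d\nu$ is finite for some $\alpha>0$. For $x\in B(p,1)$ and small $r$ we get
$$
{\sup}_{B(x,r)}|f|^\alpha\ge\nu(B(x,r))/A\ge c\,r^{2n}/A .
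$$
Thus $f$ vanishes to order at most $2n/\alpha$ at $x$. \qed

\section{Appendix}

Both arguments below are standard. We include them to show that the constants depend only on $n$.

\begin{proof}[Proof of Lemma \ref{le:yau}]
For $s\ge0$ put $g=(h-\Phi-s)_+$ and $V(s)=m(\{g>0\})$. The closed form $S=\sum_j\theta_\Phi^j\wedge\theta_h^{n-1-j}$ satisfies $S\ge(\theta/2)^{n-1}$, and
$$
\int_\Omega dg\wedge d^cg\wedge S=\int_\Omega g\,(\theta_\Phi^n-\theta_h^n)\le A\int_Eg\,\theta^n .
$$
Let $q=2n/(n-1)$. Fact 1 and H\"older's inequality give
$$
\|g\|_{L^q(m)}\le C\lambda A\,m(E\cap\{g>0\})^{\frac{n+1}{2n}}\le K\,V(s)^{1/2},\qquad K:=C\lambda A\,m(E)^{1/2n}.
$$
Hence $V(s+\tau)\le(K/\tau)^q\,V(s)^{n/(n-1)}$ for all $\tau>0$. Since $V(0)\le1$, De Giorgi's iteration along $s_j=CK(1-2^{-j})$ yields $V(CK)=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:cln}]
Let $\zeta$ be Lipschitz with compact support in $\Omega$, and let $S=\omega_\varphi^j\wedge\omega^{n-1-j}$. Put $w=\varphi+2\in[1,2]$. Integration by parts and the Cauchy--Schwarz inequality give
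$$
\int\zeta^2w\,dd^c\varphi\wedge S\le\int w^2\,d\zeta\wedge d^c\zeta\wedge S .
$$
It follows that
$$
\int\zeta^2\,\omega_\varphi\wedge S\le C\int(\zeta^2+|\nabla\zeta|^2)\,\omega\wedge S .
$$
Using this $n$ times, on nested balls between $B_7$ and $B_8$, we get $\int_{B_7}\omega_\varphi^n\le C\int_\Omega\omega^n$.
\end{proof}

\end{document}
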